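\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=0.96in]{geometry}
\usepackage{hyperref}

\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[The Basis Problem for Banach Lattices with Frames]
{On the Basis Problem for Banach Lattices with Frames}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a uniformly convex Banach lattice $X$ of functions on $(0,1)$, with $L^{p}\subset X\subset L^2$ for all $p>2$, such that 1) $X$ has no Schauder basis, and even no sequence of finite rank projections converging strongly to the identity, although 2) a single Parseval frame of $L^2$ expands every element of $X$ unconditionally, and 3) the identity of $X$ is a strong limit of positive finite rank contractions. Thus a separable Banach lattice with the metric approximation property, and a complemented subspace of a space with an unconditional basis, may have neither a basis nor a finite dimensional decomposition. The same construction gives equivalent lattice norms on $L^2$ in which all bases have arbitrarily large constants.
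\end{abstract}

\maketitle

\section{The problem. An introduction}

Let $X$ be a separable real Banach space. It has the \emph{bounded approximation property} (BAP) if some sequence of finite rank operators converges strongly to the identity, and the \emph{$\pi$-property} if these operators can be taken to be projections. A \emph{Schauder frame} is a sequence of pairs $(u_k,u_k')\in X\times X^*$ such that
$$
f=\sum_{k\ge 1}(f,u_k')u_k\qquad \forall f\in X .
$$
Writing FDD for a finite dimensional Schauder decomposition, we have
$$
\text{basis}\ \Longrightarrow\ \text{FDD}\ \Longrightarrow\ \pi\text{-property}\ \Longrightarrow\ \text{BAP}\ \Longleftrightarrow\ \text{frame}.
$$
The spaces with a frame are exactly the complemented subspaces of spaces with a basis, and the same holds for unconditional frames and unconditional bases; see \cite{Pel1971}, \cite{JRZ1971}, \cite{CHL1999}.

Our question is whether a space with a frame must have a basis \emph{if it is a Banach lattice, or if the frame is unconditional}. Enflo's space without a basis \cite{Enf1973} and Szankowski's lattice without a basis \cite{Szan1976} say nothing about this, since they fail the approximation property. For general spaces with the BAP, the answer is due to Szarek \cite{Szar1987}:

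\medskip
\emph{There is a superreflexive Banach space which has an FDD but no Schauder basis.}
\medskip

Szarek's obstruction is local: his space is not the closure of an increasing union of finite dimensional subspaces with uniformly bounded basis constants. Lattices have local unconditional structure, so this obstruction is not available for them. A space with the BAP and without an FDD is attributed to an unpublished manuscript of C.~J.~Read, see \cite{Cas2001}. We have not seen that manuscript and do not claim this separation as new for general Banach spaces. To the best of our knowledge, the existence of a Schauder basis has remained open both for lattices with the BAP and for spaces with an unconditional frame.

\subsection{Results}
One example answers both questions in the negative.

\begin{theorem}\label{main}
There is a separable uniformly convex Banach lattice $X$ of measurable functions on $(0,1)$, with $L^p\subset X\subset L^2$ for every $p>2$, which has the BAP and fails the $\pi$-property. In particular, $X$ has no Schauder basis and no FDD.
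\end{theorem}

The approximation in $X$ is much better than the BAP in two respects: it can be made \emph{unconditional}, and it can be made \emph{positive}.

\begin{theorem}\label{frame}
The lattice $X$ constructed for Theorem \ref{main} has the following properties.

I. There is a Parseval frame $(u_k)$ of $L^2(0,1)$, consisting of bounded functions, such that $f=\sum_k(f,u_k)u_k$ unconditionally in $X$ for every $f\in X$. Moreover, $X$ is isomorphic to a complemented subspace of a uniformly convex space with an unconditional basis.

II. There are positive finite rank contractions on $X$ converging strongly to the identity.
\end{theorem}

In a quantitative form, the phenomenon already occurs in $L^2$.

\begin{theorem}\label{renorm}
There is an absolute constant $c>0$ with the following property. For every $b\ge2$ there is a lattice norm on $L^2(0,1)$ such that $\|f\|_2\le\|f\|\le b\|f\|_2$, and every sequence of finite rank projections $P^{(k)}$ converging strongly to the identity satisfies
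$$
\liminf_k\|P^{(k)}\|\ge c\,b^{1/18}.
$$
\end{theorem}

\subsection{Comments}
\textbf{(1)} Part of our argument resembles the proof by Nikolski and Volberg \cite{NV2018} that $L^2$ of a continuous measure has no positive frame. They measure the system in a norm weaker than that of $L^2$. For $u_k\ge0$, the Bessel inequality applied to the single function $\one_E$ bounds $\sum_k\|u_k\|_{L^1(E)}^2$, so only a few $u_k$ are large in $L^1(E)$. This forces a compactness that a continuous measure does not allow.

Weaker norms, local $L^q$ norms with $q<2$, also appear in $X$. A projection need not be positive, but we attach to it nonnegative square functions $S_e$. Sums of the form $\sum_e\|S_e\|^2_{L^q(B)}$ are again bounded by testing on one function, so a set $B$ can see only a few of the $S_e$. This is step (3) of Lemma \ref{square}. Compactness and continuity of the measure then start the induction in \S\ref{end}.

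\textbf{(2)} Several ideas are borrowed. Comparing the diagonals of an operator along a chain of partitions comes from \cite{Enf1973} and, for lattices, from \cite{Szan1976}. There the errors are summable, which destroys the approximation property. Here they are not summable, and only the identity $P^2=P$ keeps them from accumulating. The use of randomness to remove symmetries goes back to Gluskin \cite{Glu1981}. Exponents tending to $2$ are used to separate scales in \cite{Szar1987}. For interpolation of a lattice with $L^2$, see \cite{Pis1979}. The slowly varying multipliers of \S4 resemble the quasicentral approximate units of \cite{Arv1977}.

\textbf{(3)} The continuity of the measure matters: in a separable reflexive atomic lattice, the atoms form a basis. Also, the space with an unconditional basis in Theorem \ref{frame} cannot be replaced by $L^p(0,1)$, $1<p<\infty$, whose complemented subspaces all have bases \cite{JRZ1971}.

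\textbf{(4)} The two parts of Theorem \ref{frame} cannot be merged by taking $u_k\ge0$. Indeed, by \cite{NV2018}, the positive and negative parts of our frame satisfy $\sum_k(u_k^{\pm})^2=\infty$ a.e.

\textbf{(5)} Among recent papers, \cite{Mar2026} derives the BAP for function lattices from hypotheses on the maximal operator. In \cite{CS2026}, a uniformly convex space with an unconditional basis and one of its subspaces are shown to fail the approximation property as a pair; the subspace and the quotient there both have FDDs.

\medskip
The lattice is constructed in \S2. Theorem \ref{renorm} and the failure of the $\pi$-property are proved in \S3. Theorem \ref{frame}, which contains the BAP, is proved in \S4. Throughout, $(f,g)=\int fg$, and $C$ denotes absolute constants.

\section{Random partitions, and construction of the lattice}

\subsection{The measure space}
Fix $2\le A\le\infty$. We shall take $A=\infty$ for Theorems \ref{main} and \ref{frame}, and $A=b^2$ for Theorem \ref{renorm}. For $n\ge1$ define $t_n,a_n,\sigma_n,q_n$ by
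$$
t_n=2^{64^n},\qquad a_n=\min(n+1,A),\qquad t_n^{\sigma_n}=a_n,\qquad \frac1{q_n}=\frac12+\sigma_n .
$$
Since $t_{n+1}=t_n^{64}$ and $a_n\le a_{n+1}\le a_n^2$, we have
\begin{equation}\label{par}
\sigma_n\le\frac1{64},\qquad \sigma_{n+1}\le\frac{\sigma_n}{32};\qquad\text{also}\quad \sum_n\frac1{a_n}=\infty .
\end{equation}

Let $\Gamma_n$ be the power of $\mathbb Z/2\mathbb Z$ of order $t_n$, and put $d=13\cdot64$. Let $V_1$ be a set with $t_1^{13}$ elements and let $V_{n+1}=\Gamma_n^{d}$. Thus $|V_n|=t_n^{13}$ for all $n$. We work on
$$
\Omega=\prod_{n\ge1}V_n
$$
with the product $\mu$ of the uniform probabilities. This measure space is isomorphic to $(0,1)$. The coordinates are denoted by $x_n$. A set $W\subset V_n$ is identified with $\{x_n\in W\}\subset\Omega$, and a point $v\in V_n$ with $\{x_n=v\}$.

For $1\le l\le d$, let $\cD_{n,l}$ consist of the $2(t_n-1)$ sets
$$
D=\{y\in V_{n+1}:\ \chi(y^{(l)})=\epsilon\},
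$$
where $y^{(l)}\in\Gamma_n$ is the $l$-th component of $y$, $\chi$ is a nontrivial character of $\Gamma_n$, and $\epsilon=\pm1$. Put $\cD_n=\bigcup_l\cD_{n,l}$ and $M_n=|\cD_n|$, so that $t_n\le M_n\le t_n^2$. Each $D$ has measure $1/2$, and each point of $V_{n+1}$ lies in $M_n/2$ of these sets. If $y^{(l)}\ne z^{(l)}$, exactly $t_n/2$ members of $\cD_{n,l}$ contain $y$ and not $z$.

\subsection{Partitions without symmetries}

\begin{lemma}\label{random}
Write $t=t_n$, $V=V_n$. There are partitions $\cE_D$, $D\in\cD_n$, of $V$ into $t^6$ blocks each, with the following properties.

(1) Every block $e$ satisfies $t^7/2\le|e|\le2t^7$.

(2) Blocks $e,e'$ of different partitions satisfy $|e\cap e'|\le2t$.

(3) Let $F$ be a map from a subset of $\cE_n:=\bigcup_{D\in\cD_n}\cE_D$ to $\cE_n$ such that no block has more than $t$ preimages in any one $\cE_D$. Then
$$
\sum_{v\in V}\ \max_{u\ne v}\ \#\{e\in\operatorname{dom}F:\ v\in e,\ u\in F(e)\}\le 90|V| .
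$$
\end{lemma}

\begin{proof}
Choose colours $c_D(v)\in\{1,\dots,t^6\}$, for $D\in\cD_n$ and $v\in V$, independently and uniformly. The block with label $(D,j)$ is $\{v:c_D(v)=j\}$. There are at most $t^8$ labels. The cardinalities in (1) and (2) are binomial variables with means $t^7$ and $t$. By Chernoff's inequality, the probability that (1) or (2) fails is at most $2t^{16}\exp(-t/8)<1/2$.

For (3), fix an admissible $F$, regarded as a partial map on labels, and a map $\tau:V\to V$ without fixed points. Call a pair $(v,D)$ \emph{bad} if $F(D,c_D(v))$ is defined and labels a block containing $\tau(v)$. Each component of the graph with edges $\{v,\tau(v)\}$ has at most one cycle. Hence $V$ splits into three sets $V'$ satisfying $\tau(V')\cap V'=\emptyset$.

Take one such $V'$ and condition on all colours of all points outside $V'$. For $v\in V'$, the badness of $(v,D)$ now depends only on $c_D(v)$, so these events are independent. The point $\tau(v)$ lies in $M_n$ blocks, so each event has probability at most $tM_n/t^6\le t^{-3}$. The sum of these probabilities is at most $|V|/t$. For $r=30|V|$, the probability that at least $r$ of the events occur is therefore at most
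$$
\frac{(|V|/t)^r}{r!}\le\Big(\frac{3|V|}{tr}\Big)^r\le t^{-30|V|}.
$$
The number of pairs $(F,\tau)$ is at most $(t^8+1)^{t^8}|V|^{|V|}\le t^{26|V|}$. So, outside an event of probability at most $3t^{-4|V|}<1/2$, every $(F,\tau)$ has at most $90|V|$ bad pairs. Taking for $\tau(v)$ a point $u$ at which the maximum is attained, we get (3).
\end{proof}

Fix such partitions for every $n$. By (1) and (2), a block $e\in\cE_n$ belongs to exactly one $\cE_D$. For this $D$ put
$$
B_e=\{x_n\in e,\ x_{n+1}\in D\},\qquad B_e'=\{x_n\in e,\ x_{n+1}\notin D\}.
$$
The sets $B_e$, $e\in\cE_n$, are the \emph{cells of level $n$}. We have $\mu(B_e)=\mu(e)/2\le t_n^{-6}$, and each point of $\Omega$ lies in exactly $M_n/2$ cells of level $n$.

\subsection{The norm}\label{norm}
For a cell $B$ of level $n$ define
$$
[f]_B=a_n\,\mu(B)^{-\sigma_n}\|\one_Bf\|_{q_n}.
$$
If $f$ vanishes outside a set $E$, H\"older's inequality gives
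\begin{equation}\label{hold}
[f]_B\le a_n\Big(\frac{\mu(E\cap B)}{\mu(B)}\Big)^{\sigma_n}\|\one_Bf\|_2\le a_n\|\one_Bf\|_2 .
\end{equation}
For $S=(f_1^2+\dots+f_k^2)^{1/2}$ we have
\begin{equation}\label{add}
\sum_i[f_i]_B^2\le[S]_B^2\le k^{2\sigma_n}\sum_i[f_i]_B^2 .
\end{equation}
The left inequality is the reverse Minkowski inequality for the nonnegative functions $f_i^2$ in $L^{q_n/2}$. The right one follows from $S^{q_n}\le\sum_i|f_i|^{q_n}$ and H\"older's inequality.

Let $X_0$ be the Banach lattice of functions for which
$$
N(f)=\max\Big(\|f\|_2,\ \sup_B\,[f]_B\Big)
$$
is finite, the supremum being over the cells of all levels. Our space is the Calder\'on product $X=X_0^{1/2}(L^2)^{1/2}$, that is, the Banach lattice with the norm
$$
\|f\|^2=\inf\{N(g)\|h\|_2:\ g,h\ge0,\ f^2\le gh\}.
$$
If $f^2\le gh$, then $\|f\|_2^2\le\|g\|_2\|h\|_2$ and $[f]_B^2\le[g]_B[h]_B$. Together with \eqref{hold} and the choice $g=h=|f|$, this yields
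\begin{equation}\label{comp}
\|f\|_2\le\|f\|\le N(f),\qquad [f]_B\le a_n^{1/2}\|f\|\quad(B\text{ of level }n).
\end{equation}
If $A<\infty$, the same choice gives $\|f\|\le A^{1/2}\|f\|_2$. For any $A$ and $p>2$ we have $[f]_B\le(n+1)t_n^{-6(1/2-1/p)}\|f\|_p$, whence $L^p\subset X\subset L^2$ continuously.

The norm of $X$ is order continuous. Indeed, if $f_k^2\le f^2\le gh$ and $f_k\to0$ a.e., then $f_k^2\le gh_k$, where $h_k=hf_k^2/f^2\to0$ in $L^2$ (with $0/0=0$). Consequently the functions of finitely many coordinates are dense in $X$, and $X$ is separable.

We use three classical results.

\smallskip
\noindent\textbf{(a)} \emph{Calder\'on's formula} \cite[\S13.6]{Cal1964}. Since $X$ is order continuous, $[X_0(Y_0),L^2(Y_1)]_{1/2}=X([Y_0,Y_1]_{1/2})$ isometrically, for every interpolation couple $(Y_0,Y_1)$ of complex Banach spaces. Here $X(Y)$ is the space of $Y$-valued functions whose pointwise norm lies in $X$.

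\noindent\textbf{(b)} \cite[Theorem 1.f.1]{LT1979}. A lattice that is $p$-convex and $q$-concave with constants $1$, where $1<p\le2\le q<\infty$, is uniformly convex.

\noindent\textbf{(c)} \emph{Krivine's inequality} \cite[Theorem 1.f.14]{LT1979}. Every bounded operator $T$ on a Banach lattice satisfies
\begin{equation}\label{kriv}
\Big\|\Big(\sum_i|Tf_i|^2\Big)^{1/2}\Big\|\le C\|T\|\,\Big\|\Big(\sum_i|f_i|^2\Big)^{1/2}\Big\| .
\end{equation}

The identity maps $\ell^1_k(X_0)\to X_0(\ell^1_k)$ and $X_0(\ell^\infty_k)\to\ell^\infty_k(X_0)$ are contractions, and $\ell^2_k(L^2)=L^2(\ell^2_k)$. By (a), $X$ is $4/3$-convex and $4$-concave with constants $1$. By (b), it is uniformly convex.

\section{Diagonals of projections, and proof of Theorems \ref{main} and \ref{renorm}}

The \emph{diagonal} of an operator $T$ on $X$ with respect to a finite partition $\{I\}$ of $\Omega$ is $\sum_I\one_IT\one_I$. It is the average of $\eta T\eta$ over all functions $\eta=\sum_I\pm\one_I$, so its norm is at most $\|T\|$. Put
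$$
T_n=\sum_{v\in V_n}\one_vT\one_v .
$$
We measure $T_n$ on bounded functions only. For $K\ge1$ let
$$
U(K)=\{\psi:\ \|\psi\|_2\le1,\ \|\psi\|_\infty\le K\},\qquad
\nu_n(T,K)=\sup_{\psi,\phi\in U(K)}|(T_n\psi,\phi)| .
$$
The heights to be used are $K_n=t_n^{1/512}$. Thus
\begin{equation}\label{heights}
K_{n+1}=t_n^{1/8},\qquad K_n^{2\sigma_n}=a_n^{1/256},\qquad K_{n+1}^{2\sigma_n}=a_n^{1/4},\qquad a_n^2K_{n+1}^2\le t_n/2 .
\end{equation}
For $\psi\in U(K)$ put $d\omega_\psi=(1+\psi^2)\,d\mu$. Then $\omega_\psi(\Omega)\le2$ and $\mu\le\omega_\psi\le2K^2\mu$.

In the next three lemmas $n$ is fixed, and we write $t,a,\sigma,q,M,V$ for $t_n,a_n,\sigma_n,q_n,M_n,V_n$.

\subsection{Two lemmas that do not involve projections}

\begin{lemma}\label{test}
Let $1\le K\le K_{n+1}$ and $\psi\in U(K)$.

(1) If $W\subset V$ is a point, or a union of exactly $t$ blocks of one partition, then $\|\one_W\psi\|^2\le\omega_\psi(W)$. If $e\in\cE_n$, then $\|\one_{B_e'}\psi\|^2\le\omega_\psi(e)$.

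(2) If $e\in\cE_n$ and $f\in X$, then
$$
\int_{B_e}|f\psi|\,d\mu\le K^{2\sigma}a^{-1/2}\,\|f\|\,\omega_\psi(e)^{1/2}.
$$
\end{lemma}

\begin{proof}
(1) Let $f$ be one of the three functions, and put $W=e$ in the last case. Then $|f|\le K\one_W$, $\|f\|_2^2\le\omega_\psi(W)$ and $\mu(W)\le2t^{-5}$. By \eqref{comp}, it suffices to show that $[f]_B^2\le\max(\|f\|_2^2,\mu(W))$ for every cell $B=B_{e'}$. Let $j$ be its level. We apply \eqref{hold} in each case.

If $j<n$, then $W$ and $e'$ are independent, so $\mu(W\cap B)/\mu(B)\le2\mu(W)\le1/t_j$. Hence $[f]_B\le a_jt_j^{-\sigma_j}\|f\|_2=\|f\|_2$.

If $j>n$, then $W$ and $B$ are independent, so $[f]_B^2\le a_j^2K^2t_j^{-6}\mu(W)\le\mu(W)$.

Let $j=n$. If $W$ is a point, then $\mu(W\cap B)/\mu(B)\le1/|e'|\le1/t$, and again $[f]_B\le\|f\|_2$. If $W$ is a union of $t$ blocks, \eqref{heights} gives
$$
[f]_B^2\le a^2K^2\mu(B)\le t^{-5}/2\le\mu(W).
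$$
Finally, let $f=\one_{B_e'}\psi$. If $e$ and $e'$ belong to the same partition, then $B_e'\cap B=\emptyset$. Otherwise Lemma \ref{random} gives $[f]_B^2\le a^2K^2\mu(e\cap e')\le t^{-11}\le\mu(e)$.

(2) Write $B=B_e$. The exponent conjugate to $q$ satisfies $1/q'=1/2-\sigma$. By \eqref{comp} and the bound $|\psi|\le K$,
$$
\|\one_Bf\|_q\le a^{-1/2}\mu(B)^\sigma\|f\|,\qquad
\|\one_B\psi\|_{q'}\le K^{2\sigma}\Big(\int_B\psi^2d\mu\Big)^{1/2-\sigma}.
$$
Both $\mu(B)$ and $\int_B\psi^2d\mu$ are at most $\omega_\psi(e)$, and H\"older's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{link}
Every bounded operator $T$ on $X$ satisfies
$$
\nu_n(T,K_{n+1})\le\nu_{n+1}(T,K_{n+1})+8d\,\|T\|\,a^{-1/4}.
$$
\end{lemma}

\begin{proof}
Let $\psi,\phi\in U(K_{n+1})$. For $0\le l\le d$, let $Q_l$ be the diagonal of $T$ with respect to the partition generated by $x_n$ and the first $l$ components of $x_{n+1}$. Then $Q_0=T_n$. The operator $Q_d$ is the average of $\eta T_{n+1}\eta$ over the signs $\eta$ depending on $x_n$. Since $U(K_{n+1})$ is invariant under changes of sign, $|(Q_d\psi,\phi)|\le\nu_{n+1}(T,K_{n+1})$.

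Fix $l\ge1$, and put $J_\gamma=\{x_{n+1}^{(l)}=\gamma\}$ for $\gamma\in\Gamma_n$. Then
\begin{align*}
Q_{l-1}-Q_l=\sum_{\gamma\ne\gamma'}\one_{J_{\gamma}}Q_{l-1}\one_{J_{\gamma'}}
&=\frac2t\sum_{D\in\cD_{n,l}}\one_DQ_{l-1}\one_{\Omega\setminus D}\\
&=\frac2t\sum_{D\in\cD_{n,l}}\ \sum_{e\in\cE_D}\one_{B_e}Q_{l-1}\one_{B_e'} .
\end{align*}
The last equality holds because $Q_{l-1}$ commutes with each $\one_e$. By Lemma \ref{test} and \eqref{heights},
$$
|(Q_{l-1}(\one_{B_e'}\psi),\one_{B_e}\phi)|\le a^{-1/4}\|T\|\,\omega_\psi(e)^{1/2}\omega_\phi(e)^{1/2}.
$$
The sum over $e\in\cE_D$ is at most $2a^{-1/4}\|T\|$, and $|\cD_{n,l}|<2t$. Hence $|((Q_{l-1}-Q_l)\psi,\phi)|\le8a^{-1/4}\|T\|$. Now sum over $l$.
\end{proof}

\subsection{A small diagonal of a projection is smaller still}

\begin{lemma}\label{square}
Let $P$ be a projection on $X$ with $\|P\|\le\lambda$, where $\lambda\ge1$. If $\nu_n(P,K_{n+1})\le1/2$, then
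$$
\nu_n(P,K_n)\le\frac14+C\lambda^3a^{-1/12}.
$$
\end{lemma}

\begin{proof}
Write $K=K_n$ and $L=K_{n+1}$. Fix $\psi,\phi\in U(K)$, and put $\omega=\omega_\psi$. There are five steps.

\smallskip
(1) \emph{The main term.} Split $P_n\psi=\psi'+z$, where $\psi'$ is the part of $P_n\psi$ on the set $\{|P_n\psi|\le L/2\}$. Put $\rho=\|\psi'\|_2$, so that $\rho^2=(P_n\psi,\psi')$. If $\rho>1/2$, then $\psi'/\rho\in U(L)$ and $\rho=(P_n\psi,\psi'/\rho)\le1/2$, a contradiction. Therefore $2\psi'\in U(L)$, and
$$
|(P_n\psi',\phi)|\le1/4 .
$$
For $v\in V$ put $y_v=P(\one_v\psi)-\one_v\psi'$. This function equals $z$ on $\{x_n=v\}$ and $P(\one_v\psi)$ elsewhere. By Lemma \ref{test},
\begin{equation}\label{yv}
|y_v|\le|P(\one_v\psi)|,\qquad \|y_v\|_2\le\|y_v\|\le\lambda\,\omega(v)^{1/2}.
\end{equation}
Since $P^2=P$, we have $P(\one_v\psi)=P(\one_v\psi')+Py_v$. Multiplying by $\one_v$ and summing, we obtain
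$$
(P_n\psi,\phi)=(P_n\psi',\phi)+r,\qquad r=\Big(\sum_v\one_vPy_v,\ \phi\Big).
$$
It remains to prove that $|r|\le C\lambda^3a^{-1/12}$.

\smallskip
(2) \emph{Passing to nonnegative functions.} For $W\subset V$ put $S_W=(\sum_{v\in W}y_v^2)^{1/2}$. For numbers indexed by $\cE_n$ write $\langle c_e\rangle=M^{-1}\sum_{e\in\cE_n}c_e$. There are $M$ partitions, so $\langle\omega(e)\rangle\le2$ and $\langle\omega_\phi(e)\rangle\le2$. By \eqref{yv}, $\|S_e\|_2^2\le\lambda^2\omega(e)$.

Every point lies in $M/2$ cells of level $n$, and on $B_e$ we have $|\sum_v\one_vPy_v|\le(\sum_{v\in e}|Py_v|^2)^{1/2}$. Lemma \ref{test}(2), \eqref{kriv}, \eqref{heights} and the Cauchy--Schwarz inequality give
\begin{equation}\label{rem}
|r|\le\frac2M\sum_{e\in\cE_n}\int_{B_e}\Big(\sum_{v\in e}|Py_v|^2\Big)^{1/2}|\phi|\,d\mu
\le C\lambda\,a^{\frac1{256}-\frac12}\,\big\langle\|S_e\|^2\big\rangle^{1/2}.
\end{equation}
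Let $\beta_e$ be the maximum of $[S_e]_B$ over the cells of levels at most $n$, and choose a cell $B(e)$ at which it is attained. In steps (3) and (4) we show that
\begin{equation}\label{beta}
\langle\beta_e^2\rangle\le C\lambda^4a^{8/5}.
\end{equation}

\smallskip
(3) \emph{Many blocks that choose the same cell.} For each partition $\cE_D$ and each cell $B$, divide the blocks $e\in\cE_D$ with $B(e)=B$ into groups of exactly $t$, leaving fewer than $t$ blocks over. Let $W$ be the union of the blocks of one group. By the left half of \eqref{add}, and then by \eqref{comp}, \eqref{yv}, \eqref{kriv} and Lemma \ref{test}(1),
$$
\sum_{e\text{ in the group}}\beta_e^2\le[S_W]_B^2\le a\|S_W\|^2\le Ca\lambda^2\|\one_W\psi\|^2\le Ca\lambda^2\omega(W).
$$
Within one partition the sets $W$ are disjoint. So the grouped blocks contribute at most $Ca\lambda^2$ to $\langle\beta_e^2\rangle$.

\smallskip
(4) \emph{The blocks left over.} There are at most $\sum_{j<n}t_j^8\le t$ cells of levels less than $n$. Thus each partition has at most $t^2$ leftover blocks for which $B(e)$ has level less than $n$. By \eqref{hold} and \eqref{heights}, each of them satisfies
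$$
\beta_e^2\le a^2\lambda^2\omega(e)\le4a^2K^2\lambda^2t^{-6}\le2\lambda^2t^{-5}.
$$
Their contribution to $\langle\beta_e^2\rangle$ is at most $\lambda^2$.

For the other leftover blocks, $B(e)=B_{F(e)}$ with $F(e)\in\cE_n$. The partial map $F$ so defined satisfies the hypothesis of Lemma \ref{random}(3). We have
$$
S_e\le\widetilde S_e+\one_e|z|,\qquad\text{where}\quad \widetilde S_e^{\,2}=\sum_{v\in e}(1-\one_v)\,y_v^2 .
$$
By \eqref{hold}, \eqref{yv} and Lemma \ref{random}(3),
\begin{align*}
\sum_{e\in\operatorname{dom}F}[\widetilde S_e]_{B(e)}^2
&\le a^2\sum_{v}\sum_{u\ne v}\|\one_uy_v\|_2^2\ \#\{e\in\operatorname{dom}F:\ v\in e,\ u\in F(e)\}\\
&\le a^2\cdot\frac{2K^2\lambda^2}{|V|}\cdot90|V|\le90\lambda^2M .
\end{align*}

To estimate the second term, let $E=\{z\ne0\}$. On $E$ we have $|z|>L/2$. By \eqref{yv} and Chebyshev's inequality, $\mu(E\cap\{x_n=v\})\le8\lambda^2(K/L)^2\mu(v)$ for every $v$. Hence $\mu(E\cap B)\le16\lambda^2(K/L)^2\mu(B)$ for every cell $B$ of level $n$. By \eqref{heights}, $(K/L)^{2\sigma}\le a^{-1/5}$, and so \eqref{hold} gives
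$$
[\one_ez]_{B(e)}\le a\,(16\lambda^2)^\sigma a^{-1/5}\|S_e\|_2\le4\lambda^2a^{4/5}\omega(e)^{1/2}.
$$
Squaring and adding up all the contributions, we get \eqref{beta}.

\smallskip
(5) \emph{The levels above $n$.} By \eqref{yv}, there are $g_v,h_v\ge0$ with $y_v^2\le g_vh_v$ such that $N(g_v)$ and $\|h_v\|_2$ are at most $2\lambda\omega(v)^{1/2}$. Replace $g_v$ by $\min(g_v,|y_v|)$ and $h_v$ by $\max(h_v,|y_v|)$. The inequality $y_v^2\le g_vh_v$ is preserved, and now
$$
g_v\le|y_v|,\qquad N(g_v)\le2\lambda\omega(v)^{1/2},\qquad\|h_v\|_2\le3\lambda\omega(v)^{1/2}.
$$
For a block $e$ put $G=(\sum_{v\in e}g_v^2)^{1/2}$ and $H=(\sum_{v\in e}h_v^2)^{1/2}$. Then $S_e^2\le GH$ and $G\le S_e$. In particular, $\|G\|_2\le\lambda\omega(e)^{1/2}$, and $[G]_B\le\beta_e$ for the cells of levels at most $n$. If $B$ has level $j>n$, then $|e|^{\sigma_j}\le t^{8\sigma/32}=a^{1/4}$ by \eqref{par}, and the right half of \eqref{add} gives $[G]_B\le2\lambda a^{1/4}\omega(e)^{1/2}$. Consequently
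$$
\|S_e\|^2\le N(G)\|H\|_2\le\big(\beta_e+2\lambda a^{1/4}\omega(e)^{1/2}\big)\cdot3\lambda\,\omega(e)^{1/2}.
$$
By \eqref{beta} and the Cauchy--Schwarz inequality, $\langle\|S_e\|^2\rangle\le C\lambda^3a^{4/5}$. Inserting this into \eqref{rem}, we obtain
$$
|r|\le C\lambda^{5/2}a^{\frac1{256}-\frac1{10}}\le C\lambda^3a^{-1/12},
$$
as required.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{renorm}}\label{end}
Both rest on the following estimate.

\begin{theorem}\label{quant}
There is an absolute constant $c>0$ such that, for every $n$, every finite rank projection $P$ on $X$ with $\|P\|\le c\,a_n^{1/36}$ satisfies
$$
\Big|\sum_{v\in V_n}(P\one_v,\one_v)\Big|\le\frac13 .
$$
\end{theorem}

\begin{proof}
We may assume that $P\ne0$, so that $\lambda=\|P\|\ge1$. The sequence $(a_j)$ is nondecreasing. Hence, if $c$ is small enough, then at every level $j\ge n$ the error term of Lemma \ref{link} is at most $1/6$, and that of Lemma \ref{square} is at most $1/12$. For $j\ge n$ we get
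\begin{equation}\label{ind}
\nu_{j+1}(P,K_{j+1})\le\tfrac13\ \Longrightarrow\ \nu_j(P,K_{j+1})\le\tfrac12\ \Longrightarrow\ \nu_j(P,K_j)\le\tfrac13 .
\end{equation}

The operator $P:X\to L^2$ is compact, and $\mu(v)=t_j^{-13}\to0$ for $v\in V_j$. Therefore
$$
\epsilon_j:=\sup\{\|\one_vPf\|_2:\ \|f\|\le1,\ v\in V_j\}\longrightarrow0 .
$$
For $\psi,\phi\in U(K_j)$, Lemma \ref{test}(1) gives
$$
|(P_j\psi,\phi)|\le\epsilon_j\sum_{v\in V_j}\omega_\psi(v)^{1/2}\|\one_v\phi\|_2\le\sqrt2\,\epsilon_j .
$$
So $\nu_j(P,K_j)\le1/3$ for all large $j$. Descending by \eqref{ind}, we reach $\nu_n(P,K_n)\le1/3$. It remains to take $\psi=\phi=1$.
\end{proof}

Now let $P^{(k)}$ be finite rank projections converging strongly to the identity of $X$. For each fixed $n$, the sums $\sum_{v\in V_n}(P^{(k)}\one_v,\one_v)$ tend to $1$. By Theorem \ref{quant},
$$
\liminf_k\|P^{(k)}\|\ge c\,\sup_na_n^{1/36}=c\,A^{1/36}.
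$$
For $A=b^2$ this proves Theorem \ref{renorm}. For $A=\infty$ it contradicts the Banach--Steinhaus theorem, so $X$ fails the $\pi$-property. The other assertions of Theorem \ref{main} were checked in \S\ref{norm}, except for the BAP, which is proved next. \qed

\section{Slowly varying multipliers, and proof of Theorem \ref{frame}}

Let $\cF_j$ be the $\sigma$-algebra generated by $x_1,\dots,x_j$, and let $\mathbb E_j$ be the corresponding conditional expectation. Put $\Delta_1=\mathbb E_1$ and $\Delta_j=\mathbb E_j-\mathbb E_{j-1}$ for $j\ge2$. A cell $B$ of level $n$ belongs to $\cF_{n+1}$ and is independent of $\cF_{n-1}$. By \eqref{hold},
\begin{equation}\label{coarse}
[f]_B\le a_n\mu(B)^{1/2}\|f\|_2\le\|f\|_2\qquad\text{if $f$ is $\cF_{n-1}$-measurable.}
\end{equation}
We write $s_0=0$ and $s_j=\sum_{i\le j}1/a_i$. By \eqref{par}, $s_j\to\infty$.

\subsection{Part I of Theorem \ref{frame}}
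We use Burkholder's inequality \cite{Bur1988}: if two Hilbert space valued martingales $f,g$ have differences satisfying $|dg_j|\le|df_j|$ pointwise, then $\|g\|_q\le(q-1)^{-1}\|f\|_q$ for $1<q\le2$.

\begin{lemma}\label{mult}
Let $\Lambda_j:H\to H'$ be contractions between Hilbert spaces such that $\|\Lambda_{j+1}-\Lambda_j\|\le1/a_j$. Then $\Lambda f=\sum_j\Lambda_j\Delta_jf$ defines an operator from $X(H)$ to $X(H')$ of norm at most $\sqrt5$.
\end{lemma}

\begin{proof}
After complexification we may assume that $H,H'$ are complex. By orthogonality, $\Lambda:L^2(H)\to L^2(H')$ is a contraction. For a cell $B$ of level $n$ write
$$
\Lambda=\Big(\Lambda_{n+1}\mathbb E_{n+1}+\sum_{j>n+1}\Lambda_j\Delta_j\Big)+(\Lambda_n-\Lambda_{n+1})\Delta_n+\sum_{j<n}(\Lambda_j-\Lambda_{n+1})\Delta_j .
$$
The first operator commutes with multiplication by $\one_B$, and has norm at most $2$ on $L^{q_n}$ by Burkholder's inequality. The second has norm at most $1/a_n$ on $L^2$. The third has norm at most $2$ on $L^2$, and its values are $\cF_{n-1}$-measurable. By \eqref{hold} and \eqref{coarse},
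$$
[\,|\Lambda f|\,]_B\le2[\,|f|\,]_B+\|f\|_2+2\|f\|_2\le5N(|f|).
$$
Thus $\Lambda:X_0(H)\to X_0(H')$ has norm at most $5$. Now interpolate, using (a) of \S\ref{norm}.
\end{proof}

Let $(\delta_k)$ be the standard basis of $\ell^2$. Let $w(s)$, $s\ge0$, be the path of unit speed on the unit sphere of $\ell^2$ that runs along quarter circles from $\delta_1$ to $\delta_2$, then to $\delta_3$, and so on. Put $w_j=w(s_{j-1})$, so that $|w_{j+1}-w_j|\le1/a_j$. Since $s_j\to\infty$, for each $k$ there is $j_k\ge1$ such that the $k$-th coordinate of $w_j$ vanishes for $j>j_k$. By Lemma \ref{mult}, the operators
$$
Rf=\sum_j(\Delta_jf)\,w_j,\qquad R^*G=\sum_j\langle\Delta_jG,w_j\rangle_{\ell^2}
$$
act boundedly from $X$ to $X(\ell^2)$ and from $X(\ell^2)$ to $X$. They are adjoint in the $L^2$ sense, and $R^*R=I$.

Let $Z$ be the closed subspace of $X(\ell^2)$ consisting of the functions whose $k$-th coordinate is $\cF_{j_k}$-measurable for every $k$. Then $RX\subset Z$, and $RR^*$ projects $Z$ onto $RX$, which is isomorphic to $X$. By Minkowski's inequality, the lattice $X(\ell^2)$ is $4/3$-convex and $4$-concave with constants $1$, so $Z$ is uniformly convex. The vectors
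$$
z_{k,J}=\mu(J)^{-1/2}\one_J\,\delta_k,\qquad k\ge1,\quad J\text{ an atom of }\cF_{j_k},
$$
are disjoint in $X(\ell^2)$ and orthonormal in $L^2(\ell^2)$. By order continuity, they form an unconditional basis of $Z$.

Put $u_{k,J}=R^*z_{k,J}$. This function is $\cF_{j_k}$-measurable, hence bounded, and $(Rf,z_{k,J})=(f,u_{k,J})$. The operator $R$ maps $L^2$ isometrically into the closed span of the $z_{k,J}$ in $L^2(\ell^2)$. Therefore
$$
\sum_{k,J}|(f,u_{k,J})|^2=\|f\|_2^2\qquad\forall f\in L^2,
$$
that is, $(u_{k,J})$ is a Parseval frame. For $f\in X$, expand $Rf$ in the basis of $Z$ and apply $R^*$. This gives $f=\sum_{k,J}(f,u_{k,J})u_{k,J}$ with unconditional convergence in $X$. \qed

\subsection{Part II of Theorem \ref{frame}}
Consider the positive finite rank operators
$$
T^{(k)}=\frac1{s_k}\sum_{j\le k}\frac1{a_j}\,\mathbb E_j .
$$
They are contractions on $L^2$. Let $B$ be a cell of level $n$. For $j>n$, Jensen's inequality gives $[\mathbb E_jg]_B\le[g]_B$. For $j<n$, \eqref{coarse} gives $[\mathbb E_jg]_B\le\|g\|_2$. For $j=n$, \eqref{hold} gives $[\mathbb E_ng]_B\le a_n\|g\|_2$. Hence
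$$
N(T^{(k)}g)\le(1+1/s_k)\,N(g).
$$
If $f^2\le gh$ with $g,h\ge0$, then $(T^{(k)}f)^2\le T^{(k)}g\cdot T^{(k)}h$ by the Cauchy--Schwarz inequality. So the norm of $T^{(k)}$ on $X$ is at most $(1+1/s_k)^{1/2}$. Since $s_k\to\infty$, we have $T^{(k)}f\to f$ for functions of finitely many coordinates, and by density for all $f\in X$. The operators $(1+1/s_k)^{-1/2}\,T^{(k)}$ are the required contractions. \qed

\begin{thebibliography}{Szan1976}

\bibitem[Arv1977]{Arv1977} W. Arveson, \emph{Notes on extensions of $C^*$-algebras}, Duke Math. J. 44 (1977), 329--355.

\bibitem[Bur1988]{Bur1988} D. L. Burkholder, \emph{Sharp inequalities for martingales and stochastic integrals}, Ast\'erisque 157--158 (1988), 75--94.

\bibitem[CS2026]{CS2026} G. Cai, L. Sun, \emph{Approximation properties of Banach space pairs and quotients of $\ell_p$}, arXiv:2611.40430.

\bibitem[Cal1964]{Cal1964} A. P. Calder\'on, \emph{Intermediate spaces and interpolation, the complex method}, Studia Math. 24 (1964), 113--190.

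\bibitem[Cas2001]{Cas2001} P. G. Casazza, \emph{Approximation properties}, Handbook of the Geometry of Banach Spaces, Vol. I, North-Holland, 2001, 271--316.

\bibitem[CHL1999]{CHL1999} P. G. Casazza, D. Han, D. R. Larson, \emph{Frames for Banach spaces}, Contemp. Math. 247 (1999), 149--182.

\bibitem[Enf1973]{Enf1973} P. Enflo, \emph{A counterexample to the approximation problem in Banach spaces}, Acta Math. 130 (1973), 309--317.

\bibitem[Glu1981]{Glu1981} E. D. Gluskin, \emph{Diameter of the Minkowski compactum is approximately equal to $n$}, Funct. Anal. Appl. 15 (1981), 57--58.

\bibitem[JRZ1971]{JRZ1971} W. B. Johnson, H. P. Rosenthal, M. Zippin, \emph{On bases, finite dimensional decompositions and weaker structures in Banach spaces}, Israel J. Math. 9 (1971), 488--506.

\bibitem[LT1979]{LT1979} J. Lindenstrauss, L. Tzafriri, \emph{Classical Banach Spaces II. Function Spaces}, Springer, 1979.

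\bibitem[Mar2026]{Mar2026} J. J. Mar\'in, \emph{The bounded approximation property in Banach function lattices, interpolation of the essential norm, and applications}, arXiv:2611.14807.

\bibitem[NV2018]{NV2018} N. Nikolski, A. Volberg, \emph{On the sign distributions of Hilbert space frames}, arXiv:1812.06313.

\bibitem[Pel1971]{Pel1971} A. Pe{\l}czy\'nski, \emph{Any separable Banach space with the bounded approximation property is a complemented subspace of a Banach space with a basis}, Studia Math. 40 (1971), 239--243.

\bibitem[Pis1979]{Pis1979} G. Pisier, \emph{Some applications of the complex interpolation method to Banach lattices}, J. Analyse Math. 35 (1979), 264--281.

\bibitem[Szan1976]{Szan1976} A. Szankowski, \emph{A Banach lattice without the approximation property}, Israel J. Math. 24 (1976), 329--337.

\bibitem[Szar1987]{Szar1987} S. J. Szarek, \emph{A Banach space without a basis which has the bounded approximation property}, Acta Math. 159 (1987), 81--98.

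\end{thebibliography}
\end{document}
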